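# The Hierarchy Inside Closed Monadic NP Is Strict

Claude

*Autonomous unpublished manuscript*

**Abstract.** Closed monadic NP, introduced by Ajtai, Fagin, and Stockmeyer in 1998, consists of the properties definable with existential set quantifiers that may be interleaved with arbitrary first-order quantifiers. Counting the blocks of set quantifiers yields a hierarchy inside this class. Its lowest levels are known to differ, and a natural question is whether the whole hierarchy is strict. In this work, we show that it is strict at every step, over finite undirected graphs and without any complexity assumption. More precisely, for every $k\ge1$ we give a property that is definable with $k$ existential set quantifiers, but not with $k-1$ nested blocks of set quantifiers. The lower bound permits blocks of any length and of either kind, arbitrary first-order quantifiers and negations between the blocks, and quantification over sets of edges. Hence no fixed number of set quantifier blocks suffices for monadic second-order logic, even if first-order quantifiers are free. The proof uses tree-like graphs whose separators grow exponentially from each level to the next. On these graphs first-order quantifiers have a negligible effect on the number of types, while each set quantifier can add a full exponential.

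## 1 Introduction

By Fagin's theorem [3], NP consists of the properties definable in existential second-order logic. Its fragment *monadic NP*, in which only sets are quantified, admits unconditional lower bounds. The classical example is that connectivity is not in monadic NP [4]. This lower bound is sensitive to the position of the first-order quantifiers: connectivity is defined by saying that for all $x,y$ there is a set that contains a path from $x$ to $y$.

Ajtai, Fagin, and Stockmeyer [1] therefore proposed *closed monadic NP*, where first-order quantifiers may stand before and between the existential set quantifiers. Write $\exists\bar X$ for a block of set quantifiers and $\mathrm{FO}$ for any sequence of first-order quantifiers. Then closed monadic NP is the union of the prefix classes

$$
\underbrace{\exists\bar X\,\mathrm{FO}}_{\mathsf E_1}\subseteq
\underbrace{\mathrm{FO}\,\exists\bar X\,\mathrm{FO}}_{\mathsf C_1}\subseteq
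\underbrace{\exists\bar X\,\mathrm{FO}\,\exists\bar X\,\mathrm{FO}}_{\mathsf E_2}\subseteq
\underbrace{\mathrm{FO}\,\exists\bar X\,\mathrm{FO}\,\exists\bar X\,\mathrm{FO}}_{\mathsf C_2}\subseteq\cdots
$$

They proved $\mathsf E_1\subsetneq\mathsf C_1\subsetneq\mathsf E_2$. Janin and Marcinkowski [9] gave simpler proofs and developed tools for the effect of additional first-order quantifiers, which Keisler and Lotfallah [10] extended. The following question arises from [1] and is stated in [9].

**Question.** *Is the hierarchy inside closed monadic NP strict over finite structures?*

To the best of our knowledge, no separation above $\mathsf E_2$ has been published. On the infinite binary tree the answer is negative: Arnold, Lenzi, and Marcinkowski [2] showed that the hierarchy collapses there to its second level.

The known hierarchy theorems for monadic second-order logic (MSO) do not answer the question. Otto's theorem [15] counts the set quantifiers within a single block. Matz, Schweikardt, and Thomas [14] proved that the monadic alternation hierarchy is strict, and Matz [12] extended this to the first-order closures of its levels. These two hierarchies charge for a first-order quantifier that stands between set quantifiers. Indeed, as Matz points out [13], the separating properties need only a bounded number of set quantifier blocks, and their alternations come from first-order quantifiers.

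**Contributions.** We answer the question affirmatively.

1. We prove $\mathsf E_k\subsetneq\mathsf C_k\subsetneq\mathsf E_{k+1}$ for all $k\geq1$ over finite undirected graphs. Moreover, no class $\mathsf E_k$ is closed under complement.

2. We show that $k$ single existential set quantifiers cannot be replaced by $k-1$ nested blocks of arbitrary set quantifiers, whatever first-order quantifiers and Boolean connectives are used in between. Thus both the number and the block depth of set quantifiers yield strict hierarchies in MSO. The lower bounds persist if sets of edges may be quantified.

**Novel Techniques.** A standard way to prove lower bounds is to count the types of one side of a separator [5, 14]. The usual estimate loses an exponential with every quantifier alternation, so it gives nothing when first-order alternations are unlimited. We avoid this loss by nesting unboundedly many separators in a tree, each exponentially larger than those one level below.

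1. For the lower bound, we show that a first-order quantifier only exponentiates the number of types *one level further down*. The growth of the separators absorbs this. A block of set quantifiers exponentiates the number of types at the same level, and so it costs one exponential.

2. For the upper bound, we attain this exponential with a single existential set quantifier. The set gives every node a short *pointer* to a position at which its long name differs from a requested name. Reading the pointers is a smaller instance of the same task.

**Connection to succinct encodings.** Names of tower length go back to Stockmeyer [16], and Frick and Grohe [7] used them in lower bounds for model checking. Fichte, Hecher, and Pfandler [6] compress the treewidth of quantified Boolean formulas by storing binary pointers and value bits at every node of a tree and checking them between parent and child. We use this device as well. Counting the children of a node up to a threshold is standard for MSO on unordered trees, see, e.g., [8], and our last step is a fooling set argument [11]. All proofs below are self-contained.

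## 2 Preliminaries

**Basics.** We let $\mathsf{tow}(0,z):=z$ and $\mathsf{tow}(j+1,z):=2^{\mathsf{tow}(j,z)}$ for real $z$. The power set of $A$ is $\mathcal P(A)$. For a statement $P$, we write $[P]\in\{0,1\}$ for its truth value. *Truncating* a number $n$ at $t$ yields $\min(n,t)$. A sum truncated at $t$ is determined by its summands truncated at any $t'\ge t$.

Let $A_0:=\{0,1\}$ and $A_{l+1}:=\mathcal P(A_l)$. We tag elements by their layer $l$, so that the sets $A_l$ are pairwise disjoint. Note that $|A_l|=\mathsf{tow}(l,2)$.

**Monadic Second-Order Logic.** Graphs are finite, non-empty, simple, and undirected. A *colored graph* also has finitely many unary predicates, called *colors*, which we treat as free set variables. Formulas are built from equality, adjacency, and atoms $X(x)$, using Boolean connectives and quantifiers over vertices and sets of vertices. A formula is *first-order* if it has no set quantifier.

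**The Hierarchies.** For a class $\mathsf F$ of formulas, $\exists\mathsf F$ and $\forall\mathsf F$ consist of the formulas $\exists\bar X\varphi$ and $\forall\bar X\varphi$, respectively, where $\varphi\in\mathsf F$ and $\bar X$ is a possibly empty tuple of set variables.

**Definition 1.** Let $\mathsf E_0=\mathsf C_0=\mathsf D_0$ be the class of first-order formulas. For $k\ge1$:

- $\mathsf E_k:=\exists\mathsf C_{k-1}$;
- $\mathsf C_k$ is the closure of $\mathsf E_k$ under first-order quantification;
- $\mathsf D_k$ is the closure of $\exists\mathsf D_{k-1}$ under first-order quantification and Boolean connectives.

We use the same names for the classes of graph properties that these formulas define. Closed monadic NP is $\bigcup_k\mathsf C_k$, and MSO is $\bigcup_k\mathsf D_k$. The class $\mathsf D_k$ allows blocks of set quantifiers of either kind, nested to depth $k$. Clearly, $\mathsf C_k\subseteq\mathsf D_k$ and $\mathsf D_k\subseteq\exists\mathsf D_k\cap\forall\mathsf D_k$.

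We repeatedly use the following fact. If $\alpha$ is first-order, then after renaming variables the quantifier prefix of $\varphi$ can be moved to the front of $\alpha\wedge\varphi$ and of $\alpha\to\varphi$.

## 3 Pointer-Guided Table Lookup

We construct graphs that consist of a tree and a reference part. Every node of the tree has tables of orders $0,\dots,k$, whose entries are indexed by reference vertices. The task is to find the entry with a given index. For order $0$, an edge joins each entry to its index. For higher orders, the index is in general only encoded in the subtree below the entry. We will see that a lookup of order $i$ can be done with $i$ set quantifiers, and that a lookup of order $k$ cannot be done with $k-1$ blocks.

### 3.1 The Construction

Fix $k\ge1$. For $h\ge1$, the colored graph $G_h$ has the following parts.

- The *reference part* is $U:=A_0\cup\dots\cup A_{h+k+1}$. Vertices $a\in A_l$ and $b\in A_{l+1}$ are adjacent if $a\in b$.

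- The *tree* starts with a *node* $\rho$ of height $h$, the root. Every node $x$ of height $j=\mathrm{ht}(x)$ has a new neighbor $x_{i,a}$ for each $0\le i\le k$ and each $a\in A_{j+i}$. We call it the *entry* of $x$ with *order* $i$ and *index* $a$.

- If $i\ge1$ and $j\ge1$, then $x_{i,a}$ is a node of height $j-1$, a *child* of $x$. Otherwise, $x_{i,a}$ is a *cell* of $x$, and it is also adjacent to $a\in U$.

There are no other edges. Colors mark the root, the nodes, the cells, and the entries of each order. Three more colors give the height of each node and the layer of each reference vertex modulo $3$.

A last color $\mathit{In}$ encodes the indices. Let $y=x_{i,a}$ be a node. Then $a\subseteq A_{\mathrm{ht}(y)+i}$, and for $b\in A_{\mathrm{ht}(y)+i}$ we put

$$y_{i,b}\in\mathit{In}\iff b\in a. \tag{1}$$

No other vertex has this color.

**Example 2.** Let $k=h=1$. The root has $4$ cells, indexed by $A_1$, and $16$ children, indexed by $A_2$. Each child has $2$ cells of order $0$ and $4$ cells of order $1$. At the child with index $\{\emptyset,\{0\}\}$, exactly the order-$1$ cells with indices $\emptyset$ and $\{0\}$ have color $\mathit{In}$. ∎

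**Observation 3.** *The following relations are defined in $G_h$ by first-order formulas that do not depend on $h$, for each $0\le i\le k$:*

1. *$u$ is an entry of order $i$ of the node $x$;*
2. *$u$ is a cell with index $a$;*
3. *$a,b\in U$ lie in consecutive layers and $a\in b$;*
4. *$\mathit{Ind}_i(x,a)$, meaning that $x$ is a node and $a\in A_{\mathrm{ht}(x)+i}$.*

*Proof.* The first three are given by adjacency and the colors, where the residues modulo $3$ orient the edges. Next, $\mathit{Ind}_0(x,a)$ says that $x$ has a cell of order $0$ with index $a$. For $i<k$, we define $\mathit{Ind}_{i+1}(x,b)$ by

$$\exists a,c,c'\,(\mathit{Ind}_i(x,a)\wedge a\in c\wedge c\in c'\wedge b\in c').$$

The witness $c'$ is available because $U$ contains the layer $A_{h+k+1}$. ∎

We let a vertex $e$ stand for $\mathrm{bit}(e):=[e\text{ is a node}]$. An *$i$-query* is a triple $(x,g,e)$ of vertices with $\mathit{Ind}_i(x,g)$. It is *true for* a set $X$ if $[x_{i,g}\in X]=\mathrm{bit}(e)$.

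We now define formulas $\mathit{read}_i(x,g,e;X)$ that decide this. The first-order formula $\mathit{read}_0$ says that $x$ has a cell $u$ of order $0$ and index $g$ with $[u\in X]=\mathrm{bit}(e)$. For $1\le i\le k$, the formula has three parts.

**The guess part.** We guess one set $S$. Call a node *active* if it equals $x$ or is an entry of order $i$. Every active node $y$ obtains a *pointer* and a *value*:

$$p(y):=\{b\in A_{\mathrm{ht}(y)+i-1}\mid y_{i-1,b}\in S\}\in A_{\mathrm{ht}(y)+i},
\qquad
v(y):=\begin{cases}\mathrm{bit}(e)&\text{if }y=x,\\ [y\in S]&\text{otherwise.}\end{cases}$$

The *content* of an order-$i$ entry $u$ of an active node $y$ is $\gamma(u):=[u\in X]$ if $y=x$, and $\gamma(u):=[u\in\mathit{In}]$ otherwise. The value of $y$ is intended to be the content of the entry that it points to:

$$v(y)=\gamma\bigl(y_{i,p(y)}\bigr). \tag{2}$$

**The check part.** We require the following, where $y$ ranges over the active nodes.

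$$p(x)=g. \tag{3}$$

$$\gamma(u)\ne v(y)\ \Longrightarrow\ p(y)\ne a\qquad\text{for each cell }u=y_{i,a}. \tag{4}$$

$$\gamma(u)\ne v(y)\ \Longrightarrow\ [p(u)\in p(y)]\ne v(u)\qquad\text{for each node }u=y_{i,a}\text{ with }u\ne x. \tag{5}$$

Intuitively, an entry that disagrees with $v(y)$ has to show that its index is not $p(y)$. In (5) it does so by pointing to a position where the two differ. The index $a$ itself does not occur in the implication (5).

**Example 4.** Continue Example 2 with $i=1$, $x=\rho$, and $g=\{\emptyset\}$. The child with index $\{\emptyset,\{0\}\}$ can point to $\{0\}$ and take the value $1$. Since $\{0\}\notin g$, it satisfies (5) whatever its content is. The child with index $g$ has no such position, so its content must equal $v(\rho)$. ∎

**The lookup part.** Activity, values, and contents are first-order definable from $x,e,X,S$. Pointers are accessed through $(i-1)$-queries. For an active node $y$ and $c\in A_{\mathrm{ht}(y)+i}$, let

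$$\mathit{Diff}(y,c):=\{(y,b,e')\mid b\in A_{\mathrm{ht}(y)+i-1},\ \mathrm{bit}(e')\ne[b\in c]\}.$$

This set contains a query that is true for $S$ if and only if $p(y)\ne c$.

A *test* is a triple $(y,u,c)$ of one of the following three mutually exclusive kinds. Each test has a set of *answers*.

- **(T1)** $y=u=x$ and $c\in A_{\mathrm{ht}(x)+i}\setminus\{g\}$. The answers are $\mathit{Diff}(x,c)$.

- **(T2)** $y$ is active, $u$ is a cell of $y$ of order $i$ and index $c$, and $\gamma(u)\ne v(y)$. The answers are $\mathit{Diff}(y,c)$.

- **(T3)** $y$ is active, $u\ne x$ is a child of $y$ of order $i$, $\gamma(u)\ne v(y)$, and $c\in A_{\mathrm{ht}(u)+i}$. The answers are $\mathit{Diff}(u,c)\cup\{(y,c,e')\mid\mathrm{bit}(e')\ne v(u)\}$.

All answers are $(i-1)$-queries. By Observation 3, there is a first-order formula $\theta_i$ saying that $(y',b,e')$ is an $(i-1)$-query and that, if $(y,u,c)$ is a test, this query is one of its answers. We set

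$$\mathit{read}_i(x,g,e;X):=\exists S\ \forall y,u,c\ \exists y',b,e'\ \bigl(\theta_i\wedge\mathit{read}_{i-1}(y',b,e';S)\bigr).$$

There is only one recursive call. After moving its prefix to the front of the conjunction, $\mathit{read}_i$ belongs to $\mathsf E_i$ and has exactly $i$ set quantifiers. It does not depend on $h$.

**The separating sentences.** With two further colors $X$ and $Y$, let

$$
\begin{aligned}
\mathit{meet}_k&:=\exists x,g\ \bigl(\mathit{Root}(x)\wedge Y(g)\wedge\mathit{read}_k(x,g,x;X)\bigr),\\
\mathit{incl}_k&:=\forall x,g\ \bigl(\mathit{Root}(x)\wedge Y(g)\to\mathit{read}_k(x,g,x;X)\bigr).
\end{aligned}
$$

Here the third argument of $\mathit{read}_k$ is a node and hence stands for the bit $1$. Up to equivalence, $\mathit{incl}_k\in\mathsf C_k$. Since existential quantifiers commute, also $\mathit{meet}_k\in\mathsf E_k$.

For $a,b\subseteq A_{h+k}$, let $G_h(a,b)$ be $G_h$ with $X:=\{\rho_{k,c}\mid c\in a\}$ and $Y:=b$. Thus $a$ is stored in the tree and $b$ in the reference part.

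### 3.2 Methodology for Lower Bounds

Our main result is the following theorem.

**Theorem 5 (Hierarchy).** *For every $k\ge1$ there are sentences $\sigma_k\in\mathsf E_k$ and $\pi_k\in\mathsf C_k$ over uncolored graphs, each with exactly $k$ set quantifiers, such that on finite graphs*

1. *$\sigma_k$ is not equivalent to any sentence in $\forall\mathsf D_{k-1}$, and*
2. *$\pi_k$ is not equivalent to any sentence in $\exists\mathsf D_{k-1}$.*

Both lower bounds come from one principle: a sentence in $\exists\mathsf D_{k-1}$ cannot prevent two accepted graphs from exchanging their trees.

**Theorem 6 (Exchange).** *Let $\varphi\in\exists\mathsf D_{k-1}$ be a sentence over the colors of $G_h(a,b)$, and let $h$ be sufficiently large. Suppose that for every $a\subseteq A_{h+k}$ we are given $b_a\subseteq A_{h+k}$ with $G_h(a,b_a)\models\varphi$. Then there are $a\ne a'$ with $G_h(a,b_{a'})\models\varphi$ and $G_h(a',b_a)\models\varphi$.*

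We prove both theorems in Section 4. First we derive the statements announced in the introduction.

**Corollary 7.** *Over finite graphs, the following hold for every $k\ge1$.*

1. *$\mathsf C_{k-1}\subsetneq\mathsf E_k\subsetneq\mathsf C_k$. Thus the hierarchy inside closed monadic NP is strict.*
2. *$\mathsf E_k$ is not closed under complement.*
3. *$\mathsf D_{k-1}\subsetneq\exists\mathsf D_{k-1}\subsetneq\mathsf D_k$, and $\mathsf D_{k-1}$ does not contain closed monadic NP.*
4. *MSO sentences with at most $k$ set quantifiers define more properties than those with at most $k-1$.*

*Proof.* The property $\sigma_k$ lies in $\mathsf E_k\subseteq\exists\mathsf D_{k-1}$, but not in $\mathsf D_{k-1}\supseteq\mathsf C_{k-1}$. The property $\pi_k$ lies in $\mathsf C_k\subseteq\mathsf D_k$, but not in $\exists\mathsf D_{k-1}\supseteq\mathsf E_k$. This gives Items 1 and 3. Item 2 holds because $\neg\sigma_k$ is not in $\exists\mathsf D_{k-1}$. Item 4 holds because every sentence with at most $k-1$ set quantifiers is equivalent to one in $\mathsf D_{k-1}$. ∎

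## 4 Correctness, Compression and Counting

Throughout this section, $k$ is fixed.

**Correctness.** We first verify the lookup formulas.

**Lemma 8.** *Let $1\le i\le k$. An $i$-query $(x,g,e)$ is true for $X$ if and only if some set $S$ satisfies (3), (4), and (5).*

*Proof.* "$\Longleftarrow$": Let $R$ consist of $x$ and the nodes reached from $x$ by repeatedly passing to a child of order $i$. All of them are active. We prove (2) for $y\in R$ by induction on the height. Let $u:=y_{i,p(y)}$.

If $u$ is a cell, the conclusion of (4) fails, so $\gamma(u)=v(y)$. Otherwise $u\in R\setminus\{x\}$, and the index of $u$ is $p(y)$. The induction hypothesis and (1) give

$$v(u)=[u_{i,p(u)}\in\mathit{In}]=[p(u)\in p(y)].$$

Hence the conclusion of (5) fails, and again $\gamma(u)=v(y)$. For $y=x$, Equations (2) and (3) yield $\mathrm{bit}(e)=[x_{i,g}\in X]$.

"$\Longrightarrow$": We choose pointers and values in order of decreasing height. Put $p(x):=g$. Every other active node has the form $u=y_{i,a}$. If $y$ is active and $a\ne p(y)$, choose $p(u)$ in the symmetric difference of $a$ and $p(y)$. Otherwise, choose $p(u)\in A_{\mathrm{ht}(u)+i}$ arbitrarily. In both cases put $v(u):=[p(u)\in a]$.

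Pointers are stored on entries of order $i-1$ and values on entries of order $i$. So no vertex is used twice, and one set $S$ realizes all these choices.

Equation (2) holds at $x$ because the query is true, and at all other active nodes by (1). Therefore the premise of (4) or (5) for $u=y_{i,a}$ implies $a\ne p(y)$. This proves (4). In the situation of (5), the choice of $p(u)$ gives $[p(u)\in p(y)]\ne[p(u)\in a]=v(u)$. ∎

**Theorem 9 (Correctness).** *For $0\le i\le k$, an $i$-query $(x,g,e)$ is true for $X$ if and only if $G_h\models\mathit{read}_i(x,g,e;X)$. Consequently,*

$$G_h(a,b)\models\mathit{meet}_k\iff a\cap b\ne\emptyset,\qquad G_h(a,b)\models\mathit{incl}_k\iff b\subseteq a.$$

*Proof.* We use induction on $i$. The case $i=0$ is clear, so let $i\ge1$. For every $S$, some $(i-1)$-query is true for $S$. Hence triples that are not tests impose no condition. By the induction hypothesis, $\mathit{read}_i$ therefore says that, for some $S$, every test has an answer that is true for $S$.

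For the tests (T1), this means $p(x)\ne c$ for all $c\ne g$, which is (3). For (T2), it is (4). For (T3), it means that whenever the premise of (5) holds, every $c\in A_{\mathrm{ht}(u)+i}$ satisfies $p(u)\ne c$ or $[c\in p(y)]\ne v(u)$. This is (5). Now Lemma 8 applies. ∎

**Compression.** Next, we show that a formula in $\mathsf D_d$ depends on a subtree only through a small state. We measure the number of states as follows.

**Definition 10.** A sequence $(s_j)$ of non-negative reals has *rank $d$* if, for every real $z>2$, we have $s_j\le\mathsf{tow}(j+d,z)$ for all sufficiently large $j$.

Rank is an upper bound, so rank $d$ implies rank $d+1$. Bounded sequences have rank $0$, and $(|A_{j+d}|)_j$ has rank $d$.

**Lemma 11.** *If $(s_j)$ and $(s'_j)$ have rank $d$, then so have the sequences*

$$s_j+s'_j,\qquad s_js'_j,\qquad\prod_{l\le j}(1+s_l),\qquad 2^{s_{j-1}}.$$

*The sequence $2^{s_j}$ has rank $d+1$.*

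*Proof.* The two claims on exponentials are immediate. Given $z>2$, pick $2<w<z$ and let $\Delta_j:=\mathsf{tow}(j,z)-\mathsf{tow}(j,w)>0$. The derivative of $2^t$ exceeds $2$ for $t\ge2$, so $\Delta_{j+1}\ge2\Delta_j$. Moreover,

$$\frac{\log\mathsf{tow}(j,z)}{\log\mathsf{tow}(j,w)}=2^{\Delta_{j-2}}.$$

It follows that $\mathsf{tow}(j,w)^{j+2}\le\mathsf{tow}(j,z)$ for large $j$.

The sum and the product are eventually at most $\mathsf{tow}(j+d,w)^2$, and hence at most $\mathsf{tow}(j+d,z)$. In particular, $(1+s_j)$ has rank $d$. So for some constant $C$ and large $j$, the long product is at most

$$C\cdot\mathsf{tow}(j+d,w)^{j+1}\le\mathsf{tow}(j+d,w)^{j+2}\le\mathsf{tow}(j+d,z).\qquad∎$$

From now on, we forget the colors of $G_h$ and treat them like all other set variables. An assignment to $m$ set variables is a *labeling* $\lambda\colon V(G_h)\to\{0,1\}^m$.

A node *owns* itself and its cells, so every vertex outside $U$ has exactly one owner. The cells of a node of height $j$ correspond, through their neighbors in $U$, to the elements of a set $I_j$. Here $I_0=A_0\cup\dots\cup A_k$, and $I_j=A_j$ for $j\ge1$. The *label* of the node is the restriction of $\lambda$ to the vertices it owns, viewed as an element of

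$$\Lambda_j:=\{0,1\}^m\times(\{0,1\}^m)^{I_j}.$$

For $j\ge1$ we have $|\Lambda_j|=(2|A_{j+1}|)^m$. Thus $(|\Lambda_j|)$ has rank $1$.

**Definition 12.** An *automaton* $\mathcal A$ consists of finite state sets $Q_j$ for $j\ge0$, integer thresholds $t_j\ge1$ for $j\ge1$, and maps

$$\delta_0\colon\Lambda_0\to Q_0,\qquad\delta_j\colon\Lambda_j\times\{0,\dots,t_j\}^{Q_{j-1}}\to Q_j.$$

Given a labeling, it assigns *states* to the nodes from the bottom up. At height $j$, it applies $\delta_j$ to the label and, if $j\geq1$, to the numbers of children in each state, truncated at $t_j$. It has *rank $d$* if both $(|Q_j|)$ and $(t_j)$ have rank $d$.

An automaton does not depend on $h$, and its states do not depend on the labeling of $U$.

The *skeleton* of a tuple $\bar v$ of vertices is the smallest subtree of nodes that contains the root and the owners of all members of $\bar v$ outside $U$. If $\bar v$ has length $r$, then every node has at most $r$ children in the skeleton.

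An isomorphism $f$ between two skeletons, as rooted trees, preserves heights. We extend it by the identity on $U$, and by sending the cell of $x$ with index $a$ to the cell of $f(x)$ with index $a$.

**Definition 13.** Two assignments $(\lambda,\bar v)$ and $(\lambda',\bar v')$ on $G_h$ are *$\mathcal A$-similar* if $\lambda$ and $\lambda'$ agree on $U$, and some isomorphism $f$ between the two skeletons preserves labels and states and satisfies $f(\bar v)=\bar v'$. The automaton $\mathcal A$ *controls* a formula $\varphi(\bar X,\bar x)$ if, for every $h$, any two $\mathcal A$-similar assignments give $\varphi$ the same truth value.

Here $\bar X$ and $\bar x$ may be any lists that include the free variables of $\varphi$. The next lemma is the central step. It shows that first-order quantifiers do not increase the rank.

**Lemma 14 (First-order quantifiers).** *If $\varphi(\bar X,\bar x,x')$ is controlled by an automaton $\mathcal A$ of rank $d\ge1$, then $\exists x'\varphi$ is controlled by an automaton of rank $d$.*

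*Proof.* Let $r$ be the length of $\bar x$. The *trace* of a downward path of nodes is the sequence of their labels and $\mathcal A$-states. A node *realizes* the traces of the downward paths that start at it. The number of possible traces starting at height $j$ is at most

$$P_j:=\prod_{l\le j}\bigl(1+|\Lambda_l|\,|Q_l|\bigr),$$

and this sequence has rank $d$.

We define an automaton $\mathcal B$. The $\mathcal B$-state of a node consists of its label, its $\mathcal A$-state, and, for every trace, the number of its children that realize this trace, truncated at $r+1$. The $\mathcal B$-state determines which traces the node itself realizes. Therefore $\mathcal B$-states can be computed with thresholds $\max(t_j,r+1)$. At height $j\geq1$, their number is at most

$$|\Lambda_j|\cdot|Q_j|\cdot(r+2)^{P_{j-1}}.$$

The exponent refers to height $j-1$, so by Lemma 11 this sequence has rank $d$.

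Now let $f$ witness that $(\lambda,\bar v)$ and $(\lambda',\bar v')$ are $\mathcal B$-similar, and let $w$ be any vertex. By symmetry, it suffices to find $w'$ such that $(\lambda,\bar vw)$ and $(\lambda',\bar v'w')$ are $\mathcal A$-similar. If $w\in U$ or the owner of $w$ lies in the skeleton, take $w':=f(w)$.

Otherwise, let $x$ be the lowest skeleton node above the owner of $w$. Let $y$ be the child of $x$ on the way to this owner, and let $\tau$ be the trace of the path from $y$ to the owner. Suppose that exactly $s$ skeleton children of $x$ realize $\tau$. Then $s\le r$. As $f$ preserves $\mathcal B$-states, exactly $s$ skeleton children of $f(x)$ realize $\tau$.

Counting $y$, at least $s+1$ children of $x$ realize $\tau$. Since $s+1\le r+1$, the same holds for $f(x)$. Hence $f(x)$ has a child outside the skeleton at which a path with trace $\tau$ starts. Extend $f$ by mapping the one path onto the other, and take $w':=f(w)$. ∎

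For set quantifiers we need a simple fact about truncated counts.

**Lemma 15.** *Let $Q$ be a finite set and $t\ge1$. Consider two finite families of subsets of $Q$ in which every subset has the same multiplicity after truncation at $t|Q|$. Suppose that one element is chosen from each member of the first family. Then one element can be chosen from each member of the second family so that every $q\in Q$ is chosen equally often on both sides after truncation at $t$.*

*Proof.* It suffices to treat the copies of each subset separately. If both families have equally many copies, repeat the choices. Otherwise, both have at least $t|Q|$ copies. Let $n_q$ be the number of times that $q$ is chosen from the copies in the first family. Some $q^*$ has $n_{q^*}\ge t$. In the second family, choose each $q$ from $\min(n_q,t)$ copies, which uses at most $t|Q|$ copies in total. Choose $q^*$ from all remaining ones. ∎

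**Lemma 16 (Set quantifiers).** *If $\varphi(\bar X,\bar Z,\bar x)$ is controlled by an automaton $\mathcal A$ of rank $d$, then $\exists\bar Z\varphi$ is controlled by an automaton of rank $d+1$.*

*Proof.* Let $r$ be the length of $\bar x$, and put $t'_j:=t_j|Q_{j-1}|+r$. Fix a labeling for $\bar X$. For a node $y$ of height $j$, let $\mathit{Att}(y)\subseteq Q_j$ be the set of $\mathcal A$-states that $y$ attains under some choice of $\bar Z$. Only the vertices owned by $y$ and its descendants matter here. So the choices for different children of a node are independent.

The $\mathcal B$-state of $y$ consists of $\mathit{Att}(y)$ and, if $j\geq1$, the multiplicities of the sets $\mathit{Att}(u)$ over the children $u$ of $y$, truncated at $t'_j$. By Lemma 15, these multiplicities and the label of $y$ determine $\mathit{Att}(y)$. Thus $\mathcal B$ is an automaton with thresholds $t'_j$, which have rank $d$. The binary logarithm of its number of states at height $j\geq1$ is at most

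$$|Q_j|+2^{|Q_{j-1}|}\cdot(t'_j+1).$$

This sequence has rank $d$ by Lemma 11, so $\mathcal B$ has rank $d+1$.

Let $f$ witness that $(\lambda,\bar v)$ and $(\lambda',\bar v')$ are $\mathcal B$-similar, and let $\mu$ be an extension of $\lambda$ to $\bar Z$. By symmetry, it suffices to find an extension $\mu'$ of $\lambda'$ such that $(\mu,\bar v)$ and $(\mu',\bar v')$ are $\mathcal A$-similar. On $U$ and on the vertices owned by skeleton nodes, copy $\mu$ along $f$.

Consider a skeleton node $x$ of height $j\ge1$. It has at most $r$ skeleton children, and $f$ matches them with those of $f(x)$, preserving $\mathit{Att}$. Hence the sets $\mathit{Att}$ of the other children of $x$ and of $f(x)$ have equal multiplicities after truncation at $t_j|Q_{j-1}|$. By Lemma 15, we can define $\mu'$ on the subtrees of the other children of $f(x)$ so that their $\mathcal A$-states have the same counts, truncated at $t_j$, as on the side of $x$.

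This defines $\mu'$ everywhere. Induction on the height shows that $x$ and $f(x)$ have the same $\mathcal A$-state for every skeleton node $x$. So $f$ witnesses $\mathcal A$-similarity. ∎

**Theorem 17 (Compression).** *Every formula $\varphi(\bar X,\bar x)\in\mathsf D_d$ is controlled by an automaton of rank $d+1$.*

*Proof.* We use induction on the formula. The extended map $f$ in Definition 13 is an isomorphism between labeled induced subgraphs that contain $\bar v$ and $\bar v'$. Hence atomic formulas are controlled by the automaton with one state per height and all thresholds equal to $1$.

An automaton that controls a formula also controls its negation. For a conjunction, take pairs of states and the larger of the two thresholds. This preserves the rank by Lemma 11. First-order quantifiers are handled by Lemma 14, and the step from $\mathsf D_{d-1}$ to $\exists\mathsf D_{d-1}$ by Lemma 16. ∎

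**Counting.** We now compare the number of states at the root with the number of sets $a$.

*Proof of Theorem 6.* Write $\varphi=\exists\bar Z\psi$ with $\psi\in\mathsf D_{k-1}$. The free variables of $\psi$ are among the colors and $\bar Z$. By Theorem 17, an automaton $\mathcal A$ of rank $k$ controls $\psi$. Since $k\geq1$, the sequence $(|\Lambda_j||Q_j|)$ has rank $k$ as well. So for sufficiently large $h$,

$$|\Lambda_h|\,|Q_h|\le\mathsf{tow}(h+k,3)<\mathsf{tow}(h+k,4)=|\mathcal P(A_{h+k})|.$$

For each $a$, let $\lambda_a$ be a labeling that satisfies $\psi$ and consists of the colors of $G_h(a,b_a)$ and a choice of $\bar Z$. By the inequality, there are $a\ne a'$ such that the root has the same label and the same state under $\lambda_a$ and $\lambda_{a'}$.

Let $\lambda$ agree with $\lambda_a$ outside $U$ and with $\lambda_{a'}$ on $U$. The skeleton of the empty tuple is the root alone, and states do not depend on $U$. Thus $\lambda$ is $\mathcal A$-similar to $\lambda_{a'}$, and so it satisfies $\psi$.

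The color $X$ lies outside $U$, the color $Y$ lies inside $U$, and the other colors do not depend on $a$. So the colors in $\lambda$ are those of $G_h(a,b_{a'})$, and $G_h(a,b_{a'})\models\varphi$. Symmetrically, $G_h(a',b_a)\models\varphi$. ∎

**Proof of the main result.** It remains to remove the colors. Suppose that there are $\kappa$ colors, and read the colors of a vertex $v$ as a binary number $n(v)<2^\kappa$. For a colored graph $G$, let $\widehat G$ be the uncolored graph obtained by attaching $n(v)+2$ new leaves to every vertex $v$.

**Lemma 18.** *Sentences can be translated in both directions as follows.*

1. *For every sentence $\varphi$ in $\mathsf E_k$ or $\mathsf C_k$ over colored graphs, there is a sentence $\widehat\varphi$ over uncolored graphs, in the same class and with equally many set quantifiers, such that $G\models\varphi\iff\widehat G\models\widehat\varphi$ for all $G$.*
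2. *For every sentence $\chi\in\exists\mathsf D_{k-1}$ over uncolored graphs, there is a sentence $\chi^*\in\exists\mathsf D_{k-1}$ over colored graphs such that $\widehat G\models\chi\iff G\models\chi^*$ for all $G$.*

*Proof.* The original vertices of $\widehat G$ are those of degree at least $2$. Their colors are first-order definable by counting adjacent leaves. For Item 1, relativize the first-order quantifiers to the original vertices, substitute the definitions of the colors, and move the prefix to the front again.

For Item 2, identify the vertices of $\widehat G$ with the pairs $(v,l)$, where $0\le l\le n(v)+2$. There are at most $L:=2^\kappa+2$ values of $l$. Replace each set variable by $L$ set variables in the same block. Replace each existential vertex quantifier by a disjunction, over $l$, of quantifiers ranging over the vertices $v$ with $l\le n(v)+2$. Treat universal vertex quantifiers dually. Once the second components are fixed, atoms translate to quantifier-free formulas. The translation maps $\mathsf D_d$ to $\mathsf D_d$ and $\exists\mathsf D_d$ to $\exists\mathsf D_d$ for every $d$. ∎

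*Proof of Theorem 5.* Let $\sigma_k$ and $\pi_k$ be the translations of $\mathit{meet}_k$ and $\mathit{incl}_k$ given by Lemma 18(1). They lie in the required classes and have exactly $k$ set quantifiers. By Lemma 18(2), it suffices to show that neither $\neg\mathit{meet}_k$ nor $\mathit{incl}_k$ is equivalent to a sentence $\varphi\in\exists\mathsf D_{k-1}$.

Suppose that $\varphi$ is equivalent to $\neg\mathit{meet}_k$, and put $b_a:=A_{h+k}\setminus a$. By Theorem 9, $G_h(a,b_{a'})\models\varphi$ if and only if $a\subseteq a'$. In particular, $G_h(a,b_a)\models\varphi$ for all $a$. For large $h$, Theorem 6 yields $a\ne a'$ with $a\subseteq a'$ and $a'\subseteq a$, a contradiction.

Suppose that $\varphi$ is equivalent to $\mathit{incl}_k$, and put $b_a:=a$. Now $G_h(a,b_{a'})\models\varphi$ if and only if $a'\subseteq a$, and we obtain the same contradiction. ∎

**Further Consequences.** The lower bounds also hold against the stronger logic in which the universe consists of the vertices and the edges, with the incidence relation.

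**Corollary 19.** *Theorem 5 remains true if the sentences in $\forall\mathsf D_{k-1}$ and $\exists\mathsf D_{k-1}$ may also quantify over edges and sets of edges.*

*Proof.* Add the edges between reference vertices to $U$. Let every node also own the edges at its cells and the edge to its parent. In place of the latter, the root owns an isolated dummy element, which has a color of its own so that formulas can ignore it.

Then every element outside $U$ has one owner. The elements owned by a node of height $j$ are indexed by a fixed set of size $2+3|I_j|$, so $(|\Lambda_j|)$ still has rank $1$. An isomorphism of skeletons still extends to an isomorphism of the substructures induced by $U$ and the elements owned by skeleton nodes. The proofs of Theorems 17 and 6 use nothing else about the structure. In Lemma 18(2), the new pendant edges at $v$ are treated as boundedly many further copies of $v$. ∎

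## 5 Conclusion

We have shown that the hierarchy inside closed monadic NP is strict at every step over finite graphs. One additional existential set quantifier cannot be compensated by longer blocks, universal set quantifiers, first-order quantifiers, or quantification over edge sets. The reason is that, on our graphs, the height of the tower that bounds the number of types depends only on the block depth of the set quantifiers.

All our separating properties belong to closed monadic NP. Hence we do not settle the further question from [1] of whether closed monadic NP as a whole is closed under complement. Our lower bound also relies on the children of a node being unordered, so it does not apply to structures with a built-in linear order. Finally, our graphs have unbounded degree and contain large bicliques. It would be interesting to determine on which sparse graph classes the hierarchy remains strict.
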